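\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hscale=0.72,vscale=0.77,centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\renewcommand{\thetheorem}{\thesection.\Alph{theorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{assumption}[proposition]{Assumption}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\newcommand{\U}{\mathbb U}
\newcommand{\V}{\mathbb V}
\newcommand{\Y}{\mathbb Y}
\newcommand{\F}{\mathbb F}
\newcommand{\Pz}{\mathbb P^0(\mathcal T)}
\newcommand{\E}{\operatorname{\mathbf E}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\dual}[1]{\langle#1\rangle}
\newcommand{\gb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
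\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Span}{\operatorname{Span}}
\newcommand{\DD}{\textsf{DDMRes}}

\title{\Large\textsc{No Optimal Test Spaces in $L^p$: Lower Bounds for Fortin Operators and the Uniform Approximation Property}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
For a well-posed problem in Hilbert spaces, every $n$-dimensional trial space has a stable test space of dimension~$n$. We show how badly this fails for problems posed in~$L^p$, such as weak advection--reaction. For every $p\in(1,\infty)$ other than~$2$, we construct $n$-dimensional trial spaces for which uniformly bounded linear Fortin operators, and quasi-optimal linear methods, need at least $\exp(n^{c/\log\log n})$ test functions. The same lower bound follows for the uniform approximation property of~$L^p$, for which Bourgain excluded polynomial bounds in 1992 and left the true growth open.

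For $1<p<2$, we show that nonlinear methods do not admit a polynomial bound either: they may need $n^{c\log n}$ test functions. For even~$p$, on the other hand, the nonlinear discrete-dual minimal-residual method is quasi-optimal with at most $n^{p-1}$ test functions.
\end{abstract}

{\footnotesize\noindent
\textbf{Keywords} Residual minimization $\cdot$ Fortin condition $\cdot$ Optimal test spaces $\cdot$ Banach spaces $\cdot$ Uniform approximation property $\cdot$ Walsh multipliers\\[.4\baselineskip]
\textbf{Mathematics Subject Classification} 41A65 $\cdot$ 46B28 $\cdot$ 46B07 $\cdot$ 65J05 $\cdot$ 65N12}

\tableofcontents

\section{Introduction}

A discretization of a well-posed equation $Bu=f$, with $B:\U\to\V^*$, sees the data through finitely many test functions. Given a trial space $\U_n\subset\U$ of dimension~$n$, one looks for a test space $\V_m\subset\V$ whose $m$ measurements determine a near-best approximation to~$u$. In Hilbert spaces $m=n$ is always enough, since one can take the \emph{optimal test space}. Approximating this space is the organizing idea of the discontinuous Petrov--Galerkin method~\cite{DG}, and of related methods for transport equations~\cite{DHSW} and their reduced models~\cite{DPW}.

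Muga, Tyler \& van der Zee~\cite{MTZ} study advection--reaction with $\U=L^p(\Omega)$, in part because taking $p$ near~$1$ can suppress Gibbs oscillations. They use the discrete-dual minimal-residual method (\DD) of~\cite{MZ}, which is nonlinear for $p\ne2$ and is quasi-optimal under a \emph{Fortin condition} on $(\U_n,\V_m)$. They find an optimal test space for the piecewise constants. They also point out that Banach spaces lack a general notion of this kind, and identify this as the obstacle to extending the stability analysis of Broersen, Dahmen \& Stevenson~\cite{BDS}. Fortin operators in~$L^p$ have since been built for further local polynomial spaces; see Cort\'es Castillo \& Gopalakrishnan~\cite{CG}. For a general trial space, a covering argument gives a compatible test space with $m\le5^n$.

In this paper we ask whether a general substitute for the optimal test space can exist, with $m$ at most polynomial in~$n$. For a fixed Fortin constant, large~$n$, and the worst trial space of dimension~$n$, the results are as follows.
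\begin{itemize}
\item For every $p\ne2$, a \emph{linear} Fortin operator needs $m\ge\exp(n^{c/\log\log n})$ (Theorem~\ref{thm:lin}).
\item For $1<p<2$, an \emph{arbitrary} Fortin operator needs $m\ge n^{c\log n}$. For even~$p$, a nonlinear one exists with $m\le n^{p-1}$ (Theorem~\ref{thm:gen}).
\end{itemize}
The two lower bounds apply to every linear, respectively every, quasi-optimal method. In the range $p<2$ that matters for the Gibbs phenomenon, the answer to our question is therefore negative. For $p=4,6,\dots$ it is positive, and the nonlinearity of \DD{} is indispensable.

The first bound also concerns an old problem in the geometry of Banach spaces. Pe\l czy\'nski \& Rosenthal~\cite{PR} proved that $L^p$ has the \emph{uniform approximation property}: for $K>1$, each $n$-dimensional subspace is fixed pointwise by an operator of norm at most~$K$ whose rank is bounded by some $k_p(n,K)$. The growth of this function is exponential for $p=1$, by Figiel, Johnson \& Schechtman~\cite{FJS}. It is not linear for $p\neq2$, by Johnson \& Pisier~\cite{JP}. The closest earlier work is that of Bourgain~\cite{Bou}. For $1<p<\infty$, $p\ne2$, he proved that $k_p$ has no polynomial bound and that it has an exponential one. He left its behaviour between these extremes open, even for translation-invariant subspaces, and we know of no later improvement of the lower bound. Theorem~\ref{thm:lin} excludes all quasi-polynomial bounds, and even all bounds $\exp\exp((\log n)^{1-\varepsilon})$. Lower bounds for $k_p$ do not carry over to nonlinear Fortin operators, as the case of even~$p$ shows, so Theorem~\ref{thm:gen} needs a separate construction.

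We briefly describe the proofs and the ideas they borrow. As in~\cite{Bou}, our spaces are spanned by Walsh functions, and averaging turns a linear operator into a multiplier. We then compare a chain of normalized traces, as Enflo~\cite{Enf} and Davie~\cite{Dav} did for the approximation problem. The new step is Lemma~\ref{lem:free}. It shows that the mean of an $L^p$~multiplier over a finite vector space is close to its mean over a family of subspaces. Their dimension is smaller by a fixed factor, and their \emph{number does not depend on the dimension}. This step can be iterated. The iteration is modelled on recursive pseudorandom generators~\cite{INW}, where a similar factor $\log\log n$ appears~\cite{BRRY}. For $p<2$ and nonlinear operators we use a classical character sum over invertible matrices (cf.~\cite{Del}). Its Walsh coefficients are all very small, yet we show that it is $L^p$-close to a short Walsh sum. The motivation is the failure of density of polynomials in $L^q$, $q>2$, for indeterminate moment problems~\cite{BC}.

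Our trial spaces are spanned by piecewise constants with global support, as reduced-basis spaces may be. The results do not restrict full finite element spaces, and they do not determine the exact growth of~$m$; see Remark~\ref{rem:open}.

Section~\ref{sec:prelim} translates the Fortin condition into statements about~$L^p$. Section~\ref{sec:main} states the main results, and Section~\ref{sec:app} derives their consequences. Appendix~\ref{sec:proofs} contains the proofs of the main results, which do not depend on the works cited above.

\section{Fortin-condition preliminaries}
\label{sec:prelim}

Let $\Omega\subset\mathbb R^d$ be a bounded domain, let $1<p<\infty$, and let $p^{-1}+q^{-1}=1$. All Banach spaces are real. We write $\norm{\cdot}_p$ for the $L^p$~norm, $\dual{\cdot,\cdot}$ for duality pairings, and $\log$ for the natural logarithm. For a finite partition $\mathcal T$ of~$\Omega$ into elements of positive measure, $\Pz$ is the space of piecewise constants.

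\begin{assumption}[Well-posedness]
\label{ass:B}
The space $\V$ is reflexive, and $B:L^p(\Omega)\to\V^*$ is a linear bijection with
\[
\gamma_B\norm{w}_p\le\norm{Bw}_{\V^*}\le M_B\norm{w}_p\qquad\forall w\in L^p(\Omega),
\]
where $\gamma_B>0$. We set $C_B:=M_B/\gamma_B$.
\end{assumption}

This assumption is in force throughout. The adjoint $B^*:\V\to L^q(\Omega)$ is then a bijection with the same two bounds.

\begin{example}[Weak advection--reaction]
The model problem is
\[
\dual{Bw,v}=\int_\Omega w\,\big(\mu v-\operatorname{div}(\boldsymbol\beta v)\big),
\]
where $\V$ is the $L^q$~graph space of functions that vanish on the outflow boundary. Conditions on $\boldsymbol\beta$ and $\mu$ that give Assumption~\ref{ass:B} are discussed in~\cite{Can,MTZ}.
\end{example}

Let $\U_n\subset L^p(\Omega)$ and $\V_m\subset\V$ be subspaces with $\dim\U_n\le n$ and $\dim\V_m=m$. The \DD{} approximation to $u=B^{-1}f$ is a minimizer
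\begin{equation}
\label{eq:dd}
u_n\in\operatorname*{arg\,min}_{w\in\U_n}\norm{f-Bw}_{(\V_m)^*}.
\end{equation}

\begin{definition}[Fortin operator]
A map $\Pi:\V\to\V_m$, not necessarily linear, is a \emph{Fortin operator} for $(\U_n,\V_m)$ with constant $C_\Pi$ if
\[
\norm{\Pi v}_\V\le C_\Pi\norm{v}_\V\quad\text{and}\quad\dual{Bw,v-\Pi v}=0\qquad\forall v\in\V,\ \forall w\in\U_n.
\]
\end{definition}

\begin{definition}[Norming spaces and reproducing operators]
A subspace $\Y\subset L^q$ is \emph{$K$-norming} for $\U_n\subset L^p$ if
\[
\norm{w}_p\le K\sup\big\{\dual{w,\phi}:\phi\in\Y,\ \norm{\phi}_q\le1\big\}\qquad\forall w\in\U_n.
\]
A bounded linear operator $R:L^p\to L^p$ \emph{reproduces} $\U_n$ if $Rw=w$ for all $w\in\U_n$.
\end{definition}

The next lemma removes $B$ from the problem. Parts (i) and~(ii) are forms of Fortin's lemma and its converse; cf.\ Ern \& Guermond~\cite{EG}.

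\begin{lemma}[Reduction to $L^p$]
\label{lem:red}\leavevmode
\begin{enumerate}[(i)]
\item If $(\U_n,\V_m)$ has a Fortin operator, then $B^*\V_m$ is $C_BC_\Pi$-norming for~$\U_n$.
\item If $B^*\V_m$ is $K$-norming for~$\U_n$, then there is a Fortin operator with $C_\Pi=C_BK$.
\item If $(\U_n,\V_m)$ has a linear Fortin operator, then $\U_n$ is reproduced by an operator of rank at most~$m$ and norm at most~$C_BC_\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi$ be a Fortin operator and put $\widetilde\Pi:=B^*\Pi B^{-*}$. For $\psi\in L^q$ and $w\in\U_n$,
\[
\widetilde\Pi\psi\in B^*\V_m,\qquad\norm{\widetilde\Pi\psi}_q\le C_BC_\Pi\norm{\psi}_q,\qquad\dual{w,\widetilde\Pi\psi}=\dual{w,\psi}.
\]
Choosing $\norm{\psi}_q=1$ with $\dual{w,\psi}=\norm{w}_p$ gives~(i). If $\Pi$ is linear, then $R=\widetilde\Pi^*$ gives~(iii).

For~(ii), put $\Y:=B^*\V_m$. The natural map $\U_n\to\Y^*$ is bounded below by $1/K$. By Hahn--Banach, and since $\Y^{**}=\Y$, the functional $w\mapsto\dual{Bw,v}$ on~$\U_n$ is represented by some $\phi\in\Y$ with $\norm{\phi}_q\le KM_B\norm{v}_\V$. Set $\Pi v:=B^{-*}\phi$.
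\end{proof}

\section{The size of compatible test spaces}
\label{sec:main}

From here on, $c$ and $C$ denote positive constants that depend only on~$p$, unless stated otherwise. We begin with linear Fortin operators, such as those built from interpolation and bubble corrections.

\begin{theorem}[Linear Fortin operators: Almost exponential size]
\label{thm:lin}
Let $1<p<\infty$ and $p\ne2$. There is $c>0$ with the following property. Let $n\ge16$ and $K\ge1$ satisfy
\[
L:=\log(K\log n)\le c\log n .
\]
Then, on every partition $\mathcal T$ with sufficiently many elements, there is a space $\U_n\subset\Pz$ of dimension at most~$n$ such that every operator~$R$ that reproduces~$\U_n$ with $\norm{R}\le K$ satisfies
\begin{equation}
\label{eq:lin}
\rank R\ \ge\ \exp\big(L\,n^{c/L}\big).
\end{equation}
The same lower bound holds for $\dim\V_m$ whenever $(\U_n,\V_m)$ has a linear Fortin operator with $C_BC_\Pi\le K$.
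\end{theorem}

\begin{proof}
See Section~\ref{sec:prooflin}. The last statement follows from Lemma~\ref{lem:red}(iii).
\end{proof}

\begin{remark}[Stability versus size]
\label{rem:trade}
If $K$ is bounded, or grows like a power of $\log n$, then \eqref{eq:lin} gives $m\ge\exp(n^{c'/\log\log n})$ for large~$n$. At the other end, take $K=n^\delta$ with $\delta>0$ small. For large~$n$, the right-hand side of~\eqref{eq:lin} is then at least $n^A$ with $A=\delta e^{c/(2\delta)}$, and $A\to\infty$ as $\delta\to0$. Thus test spaces of any fixed polynomial size leave linear Fortin constants that grow like a power of~$n$.
\end{remark}

Without linearity, the answer depends on~$p$.

\begin{theorem}[General Fortin operators: Dependence on~$p$]
\label{thm:gen}
Let $n\ge2$ and $K\ge1$. In (i) and~(ii), let $\mathcal T$ be any partition with sufficiently many elements.
\begin{enumerate}[(i)]
\item Let $1<p<2$. There is $c>0$ such that, if $\log(2K)\le c\log n$, then for some $\U_n\subset\Pz$ of dimension at most~$n$, every $K$-norming space~$\Y$ satisfies
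\[
\dim\Y\ \ge\ \exp\Big(c\,\frac{(\log n)^2}{\log(2K)}\Big).
\]
\item Let $2<p<\infty$. For some $\U_n\subset\Pz$ of dimension at most~$n$, every $K$-norming space~$\Y$ satisfies $\dim\Y\ge cK^{-p-2}n^{p/2}$.
\item Let $p$ be an even integer. For every $\U_n\subset L^p(\Omega)$, the test space
\begin{equation}
\label{eq:even}
\V_m:=B^{-*}\Span\{w_1w_2\cdots w_{p-1}:w_1,\dots,w_{p-1}\in\U_n\}
\end{equation}
has dimension $m\le\binom{n+p-2}{p-1}\le n^{p-1}$ and admits a Fortin operator with $C_\Pi=C_B$.
\end{enumerate}
The lower bounds in (i) and~(ii) hold for $\dim\V_m$ whenever $(\U_n,\V_m)$ has a Fortin operator with $C_BC_\Pi\le K$.
\end{theorem}

\begin{proof}
See Section~\ref{sec:proofgen}. The last statement follows from Lemma~\ref{lem:red}(i).
\end{proof}

The substantial part of Theorem~\ref{thm:gen} is~(i); the other two parts complete the picture. Part~(ii) is a standard random construction, with the exponent $p/2$ known from Euclidean sections of~$\ell^p$~\cite{BDGJN}. Part~(iii) extends the duality-map argument used for piecewise constants in~\cite{MTZ}. Together, (i) and~(ii) show that $p=2$ is the only exponent in $(1,\infty)$ for which all trial spaces have uniformly compatible test spaces of dimension~$O(n)$.

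\begin{remark}[What remains open]
\label{rem:open}
For linear Fortin operators, a gap remains between~\eqref{eq:lin} and the exponential upper bound. For general Fortin operators, we do not know whether the bound in Theorem~\ref{thm:gen}(i) is sharp. Nor do we know whether polynomial size suffices when $p>2$ is not an even integer.
\end{remark}

\section{Applications}
\label{sec:app}

\subsection{Quasi-optimal methods: Linear versus nonlinear}

By a \emph{method with test space}~$\V_m$ we mean any map $\mathcal A:(\V_m)^*\to L^p(\Omega)$. It need not be continuous or take values in~$\U_n$. It is \emph{quasi-optimal} with constant~$C_0$ if
\[
\big\|u-\mathcal A(Bu|_{\V_m})\big\|_p\le C_0\inf_{w\in\U_n}\norm{u-w}_p\qquad\forall u\in L^p(\Omega).
\]

\begin{proposition}[The lower bounds apply to all methods]
\label{prop:methods}
If $\mathcal A$ is quasi-optimal with constant~$C_0$, then $B^*\V_m$ is $(1+C_0)$-norming for~$\U_n$. If $\mathcal A$ is also linear, then $\U_n$ is reproduced by an operator of rank at most~$m$ and norm at most $1+C_0$. Conversely, if $B^*\V_m$ is $K$-norming for~$\U_n$, then \DD{} is quasi-optimal with $C_0=1+2C_BK$.
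\end{proposition}

\begin{proof}
Put $\Y:=B^*\V_m$. Taking $u=0$ shows that $\mathcal A(0)=0$. If $z\in\Y^\perp$, its data vanish, so $\norm{z}_p\le C_0\norm{z-w}_p$ for all $w\in\U_n$. Hence $\norm{w}_p\le(1+C_0)\operatorname{dist}(w,\Y^\perp)$, and by Hahn--Banach this is the norming property. If $\mathcal A$ is linear, take $Ru:=\mathcal A(Bu|_{\V_m})$.

Conversely, the norming property gives $\norm{w}_p\le K\gamma_B^{-1}\norm{Bw}_{(\V_m)^*}$ on~$\U_n$. For a minimizer $u_n$ in~\eqref{eq:dd} and any $w\in\U_n$,
\[
\norm{u_n-w}_p\le2K\gamma_B^{-1}\norm{B(u-w)}_{(\V_m)^*}\le2C_BK\norm{u-w}_p .
\]
The triangle inequality finishes the proof.
\end{proof}

Combining this proposition with Theorem~\ref{thm:lin} and the proof of Theorem~\ref{thm:gen}(iii) gives the following separation.

\begin{corollary}[An almost exponential gain from nonlinearity]
Let $p\in\{4,6,8,\dots\}$. For every trial space of dimension~$n$, \DD{} with the test space~\eqref{eq:even} is quasi-optimal with constant $1+2C_B$ and uses at most $n^{p-1}$ test functions. For each fixed~$C_0$ and all large~$n$, there is a trial space of dimension at most~$n$ for which every linear method with constant~$C_0$ uses at least $\exp(n^{c/\log\log n})$ test functions.
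\end{corollary}

\subsection{The pair $\U_n$ -- $B^{-*}\Pz$: A nearly minimal pair}

The test space $B^{-*}\Pz$ of~\cite{MTZ} is compatible with every $\U_n\subset\Pz$, and its dimension is the number~$N$ of elements. One might hope for a much smaller test space when $n\ll N$. Propositions~\ref{prop:finlin} and~\ref{prop:finnonlin} below rule this out. Fix $K\ge1$, and let $C$ depend also on~$K$. In each of the following cases there are infinitely many~$N$ for which the statement holds on every partition with $N$ elements.
\begin{itemize}
\item For $p\ne2$, there is $\U_n\subset\Pz$ with $n\le(\log N)^{C\log\log\log N}$ for which linear Fortin operators with $C_BC_\Pi\le K$ need $m\ge N/(2K)$.
\item For $1<p<2$, there is $\U_n\subset\Pz$ with $n\le\exp(C\sqrt{\log N})$ for which all Fortin operators with $C_BC_\Pi\le K$ need $m\ge N^{1-o(1)}$.
\end{itemize}
For the first, choose the smallest admissible $\kappa$ in Proposition~\ref{prop:finlin} and let $k\to\infty$. Then $\log n\le Ck\log k$ and $k\le C\log\log N$. For the second, take $N=2^{t^2}$ in Proposition~\ref{prop:finnonlin}.

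\subsection{The uniform approximation property of $L^p$}

Let $k_p(n,K)$ be the least~$m$ such that every subspace of $L^p(0,1)$ of dimension at most~$n$ is reproduced by an operator of norm at most~$K$ and rank at most~$m$. Theorem~\ref{thm:lin} with $\Omega=(0,1)$ gives the following.

\begin{corollary}[The uniformity function of $L^p$]
Let $1<p<\infty$ and $p\ne2$. There is $c>0$ such that, for every $K>1$ and all sufficiently large~$n$,
\[
k_p(n,K)\ \ge\ \exp\big(n^{c/\log\log n}\big).
\]
\end{corollary}

The examples come from finite sets of Walsh functions, so the same bound holds for translation-invariant subspaces on the Cantor group, the setting of~\cite{Bou}.

\appendix
\section{Proofs of the main results}
\label{sec:proofs}

\subsection{Reduction to Walsh functions}
\label{sec:walsh}

Let $\Gamma$ be a finite vector space over~$\F_2$, with dual space~$G$. We give $G$ the uniform probability measure, and write $\E$ for uniform averages over finite sets. The Walsh functions $\chi_\gamma(x):=(-1)^{x(\gamma)}$, $\gamma\in\Gamma$, form an orthonormal basis of~$L^2(G)$. For $\Lambda\subset\Gamma$, put $\U_\Lambda:=\Span\{\chi_\gamma:\gamma\in\Lambda\}$. This space is invariant under the translations $\tau_yf:=f(\cdot+y)$.

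If $\mathcal T$ has at least $|G|$ elements, pick distinct elements $T_x$, $x\in G$, and define
\[
\iota f:=\sum_{x\in G}\big(|G|\,|T_x|\big)^{-1/p}f(x)\,\mathbf 1_{T_x},\qquad
(Pu)(x):=\big(|G|\,|T_x|\big)^{1/p}\,\frac1{|T_x|}\int_{T_x}u .
\]
Then $\iota:L^p(G)\to L^p(\Omega)$ is an isometry with range in~$\Pz$, while $\norm{P}\le1$ and $P\iota=I$. If $R$ reproduces $\iota\U_\Lambda$, then $PR\iota$ reproduces~$\U_\Lambda$, with no larger norm or rank. If $\Y$ is $K$-norming for $\iota\U_\Lambda$, then $\iota^*\Y$ is $K$-norming for~$\U_\Lambda$, with no larger dimension. It therefore suffices to prove the lower bounds for spaces $\U_\Lambda\subset L^p(G)$ with $|\Lambda|\le n$.

\subsection{Proof of Theorem~\ref{thm:lin}}
\label{sec:prooflin}

Put $\rho:=\max\{p,q\}>2$ and $\sigma:=\min\{p,q\}$, and fix the integers
\begin{equation}
\label{eq:r}
r:=\Big\lceil\frac{\rho+1}{\rho-2}\Big\rceil,\qquad D_0:=2r(r+1).
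\end{equation}

\subsubsection{From operators to symbols}

Let $H$ be a finite $\F_2$-space and $g:H\to\mathbb R$. For $x$ in the dual of~$H$, put $\widehat g(x):=\E_{\gamma\in H}g(\gamma)(-1)^{x(\gamma)}$. We write $\E_{H_0}g$ for the mean of~$g$ over a subspace $H_0\subset H$. Fourier inversion gives
\begin{equation}
\label{eq:poisson}
\E_{H_0}g=\sum_{x\in H_0^\perp}\widehat g(x).
\end{equation}
Define
\[
\norm{g}_\star:=\max_{H_0\subset H}\big\|\widehat{g|_{H_0}}\big\|_{\ell^\sigma},
\]
where $H_0$ ranges over all $\F_2$-subspaces and $\ell^\sigma$ refers to counting measure. For every linear map $\Phi:H'\to H$,
\begin{equation}
\label{eq:comp}
\norm{g\circ\Phi}_\star\le\norm{g}_\star .
\end{equation}
Indeed, $\Phi$ maps a subspace $H_0'\subset H'$ onto $\Phi H_0'$. So the nonzero Fourier coefficients of $g\circ\Phi$ on~$H_0'$ are exactly those of~$g$ on~$\Phi H_0'$.

\begin{lemma}[The symbol of an operator]
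\label{lem:symbol}
Let $R$ be an operator on $L^p(G)$, and put $g(\gamma):=\dual{R\chi_\gamma,\chi_\gamma}$. Then
\[
\norm{g}_\star\le\norm{R}\qquad\text{and}\qquad|G|\,\E_\Gamma g=\tr R\le\norm{R}\,\rank R .
\]
\end{lemma}

\begin{proof}
The operator $S:=\E_{y\in G}\,\tau_yR\tau_y$ satisfies $S\chi_\gamma=g(\gamma)\chi_\gamma$ and has norm at most $\norm{R}$ on~$L^p(G)$. It is symmetric, so the same bound holds on $L^q(G)$, and hence on~$L^\sigma(G)$.

Let $H\subset\Gamma$ be a subspace and put $f:=\sum_{\gamma\in H}\chi_\gamma$. Then
\[
f(x)=|H|\,\mathbf 1[x|_H=0],\qquad(Sf)(x)=|H|\,\widehat{g|_H}(x|_H).
\]
When $x$ is uniform on~$G$, its restriction $x|_H$ is uniform on the dual of~$H$. Therefore $\|\widehat{g|_H}\|_{\ell^\sigma}=\norm{Sf}_\sigma/\norm{f}_\sigma\le\norm{R}$.

The trace identity holds because the $\chi_\gamma$ are orthonormal. Finally, $R$ has at most $\rank R$ nonzero eigenvalues, counted with multiplicity, and each has modulus at most~$\norm{R}$.
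\end{proof}

\subsubsection{Averaging over hyperplanes}

Let $\F$ be a field with $\kappa$ elements, where $\kappa\ge2$ is a power of two. In this subsection and the next, dimensions, hyperplanes and tensor products are taken over~$\F$. Every $\F$-space is also an $\F_2$-space, and Fourier coefficients and $\norm{\cdot}_\star$ refer to that structure.

\begin{lemma}[One hyperplane step]
\label{lem:one}
Let $\dim Z=i+1$ and $\dim W=j$, with $i,j\ge1$, and let $g:Z\otimes W\to\mathbb R$. If $Z_0$ ranges over the hyperplanes of~$Z$, then
\[
\big|\E_{Z\otimes W}g-\E_{Z_0}\E_{Z_0\otimes W}g\big|\le\kappa^{(j-(\rho-1)i)/\rho}\,\norm{g}_\star .
\]
\end{lemma}

\begin{proof}
Let $h\ge\kappa^i$ be the number of hyperplanes. Each annihilator $(Z_0\otimes W)^\perp$ has $\kappa^j$ elements. Two distinct hyperplanes span~$Z$, so the corresponding annihilators meet only at~$0$. By~\eqref{eq:poisson}, the difference to be estimated is, up to sign, $h^{-1}$ times the sum of $\widehat g(x)$ over $h(\kappa^j-1)$ distinct points~$x$. H\"older's inequality bounds it by
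\[
h^{-1}(h\kappa^j)^{1/\rho}\,\norm{\widehat g}_{\ell^\sigma}\le\kappa^{(j-(\rho-1)i)/\rho}\,\norm{g}_\star .\qedhere
\]
\end{proof}

This estimate is useless when $j$ is much larger than~$i$. The next lemma removes that restriction by passing through small blocks.

\begin{lemma}[Dimension-free hyperplane step]
\label{lem:free}
Let $a\ge r+1$ and $g:\F^a\otimes\F^{r+1}\to\mathbb R$. If $W$ ranges over the hyperplanes of~$\F^{r+1}$, then
\[
\big|\E_{\F^a\otimes\F^{r+1}}g-\E_W\E_{\F^a\otimes W}g\big|\le\frac6\kappa\,\norm{g}_\star .
\]
\end{lemma}

\begin{proof}
Let $e(i,j)$ be the average of $\E_{Z\otimes W}g$ over all subspaces $Z\subset\F^a$ of dimension~$i$ and $W\subset\F^{r+1}$ of dimension~$j$. We must bound $|e(a,r+1)-e(a,r)|$.

A uniformly random hyperplane of a uniformly random $(i+1)$-dimensional subspace is a uniformly random $i$-dimensional subspace. Thus Lemma~\ref{lem:one} compares neighbouring values of~$e$, in either index. By~\eqref{eq:r},
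\[
r+1-(\rho-1)r=1-(\rho-2)r\le-\rho .
\]
Applying Lemma~\ref{lem:one} in the second factor, we get
\[
|e(r+1,r+1)-e(r+1,r)|\le\kappa^{(r+1-(\rho-1)r)/\rho}\norm{g}_\star\le\kappa^{-1}\norm{g}_\star .
\]
Applying it in the first factor, for $j\in\{r,r+1\}$ and $r+1\le i<a$, we get
\[
|e(i+1,j)-e(i,j)|\le\kappa^{-1}\kappa^{-(i-r)(\rho-1)/\rho}\norm{g}_\star\le\kappa^{-1}\,2^{-(i-r)/2}\norm{g}_\star .
\]
Now follow the path $(a,r+1)\to(r+1,r+1)\to(r+1,r)\to(a,r)$. The total change is at most
\[
\Big(1+2\sum_{l\ge1}2^{-l/2}\Big)\kappa^{-1}\norm{g}_\star\le6\kappa^{-1}\norm{g}_\star .\qedhere
\]
\end{proof}

\subsubsection{The iteration}

Starting from $D_0$ in~\eqref{eq:r}, define
\[
a_k:=\lfloor D_k/r\rfloor,\qquad D_{k+1}:=(r+1)a_k .
\]
If $D_k\ge2r(r+1)$, then $a_k\ge r+1$ and $D_{k+1}\ge D_k+D_k/r-(r+1)\ge(1+\frac1{2r})D_k$. Hence
\begin{equation}
\label{eq:growth}
D_k\ge\big(1+\tfrac1{2r}\big)^kD_0\qquad\forall k\ge0 .
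\end{equation}

\begin{lemma}[A sparse quadrature rule for symbols]
\label{lem:quad}
For each $k\ge0$ there is a probability measure $\nu_k$ on~$\F^{D_k}$, supported on at most $\kappa^{D_0+(r+1)k}$ points, such that
\[
\Big|\E_{\F^{D_k}}g-\int g\,d\nu_k\Big|\le\frac{6k}\kappa\,\norm{g}_\star\qquad\forall g:\F^{D_k}\to\mathbb R .
\]
\end{lemma}

\begin{proof}
Let $\nu_0$ be uniform, and suppose that $\nu_k$ has been constructed. Identify $\F^{D_{k+1}}$ with $\F^{a_k}\otimes\F^{r+1}$. For each hyperplane $W\subset\F^{r+1}$, the space $\F^{a_k}\otimes W$ has dimension $ra_k\le D_k$. So we may choose a linear surjection
\[
\Phi_W:\F^{D_k}\to\F^{a_k}\otimes W .
\]
Let $\nu_{k+1}$ be the average over~$W$ of the images of $\nu_k$ under~$\Phi_W$. There are at most $\kappa^{r+1}$ hyperplanes, which gives the bound on the support.

Let $g:\F^{D_{k+1}}\to\mathbb R$. A linear surjection maps uniform measure to uniform measure. By~\eqref{eq:comp} and the induction hypothesis, for each~$W$,
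\[
\Big|\E_{\F^{a_k}\otimes W}g-\int g\circ\Phi_W\,d\nu_k\Big|
=\Big|\E_{\F^{D_k}}(g\circ\Phi_W)-\int g\circ\Phi_W\,d\nu_k\Big|\le\frac{6k}\kappa\norm{g}_\star .
\]
Average this over~$W$ and add the estimate of Lemma~\ref{lem:free}.
\end{proof}

\begin{proposition}[Finite model: Linear case]
\label{prop:finlin}
Let $k\ge1$ and $K\ge1$, and let $\kappa\ge12kK$ be a power of two. Put $\Gamma:=\F^{D_k}$. There is $\Lambda\subset\Gamma$ with $|\Lambda|\le\kappa^{D_0+(r+1)k}$ such that every operator~$R$ on $L^p(G)$ that reproduces~$\U_\Lambda$ with $\norm{R}\le K$ satisfies
\[
\rank R\ge\frac{|G|}{2K}\ge\kappa^{D_k-1}.
\]
\end{proposition}

\begin{proof}
Let $\Lambda$ be the support of~$\nu_k$, and let $g$ be the symbol of~$R$. Then $g=1$ on~$\Lambda$, so $\int g\,d\nu_k=1$. Lemmas~\ref{lem:symbol} and~\ref{lem:quad} give
\[
\frac{K\,\rank R}{|G|}\ge\E_\Gamma g\ge1-\frac{6kK}\kappa\ge\frac12 .\qedhere
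\]
\end{proof}

It remains to choose the parameters. Since $n\ge16$, we have $L\ge1$. Put
\[
c_1:=\frac1{5(D_0+r+1)},\qquad c:=\frac{c_1}2\log\big(1+\tfrac1{2r}\big),\qquad k:=\Big\lfloor\frac{c_1\log n}L\Big\rfloor .
\]
The hypothesis $L\le c\log n$ gives $k\ge1$, and hence $k\ge c_1\log n/(2L)$. Also $k\le\log n$. Let $\kappa$ be the least power of two with $\kappa\ge12K\log n$. Then $\kappa\ge12kK$ and
\[
L\le\log\kappa\le L+\log24\le5L .
\]
The set $\Lambda$ of Proposition~\ref{prop:finlin} therefore satisfies $\log|\Lambda|\le5L(D_0+r+1)k\le\log n$. By~\eqref{eq:growth}, every operator $R$ as in that proposition satisfies
\[
\log\rank R\ge(D_k-1)\log\kappa\ge\big(1+\tfrac1{2r}\big)^kL\ge L\,n^{c/L}.
\]
Together with Section~\ref{sec:walsh}, this proves Theorem~\ref{thm:lin}.\qed

\subsection{Proof of Theorem~\ref{thm:gen}}
\label{sec:proofgen}

There is now no linear operator to average. Instead we use the translates of a single function.

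\begin{lemma}[Functions with small coefficients are hard to norm]
\label{lem:flat}
Let $\Y\subset L^q(G)$ be $K$-norming for~$\U_\Lambda$. Let $0\ne w\in\U_\Lambda$ and $z=\sum_\gamma z_\gamma\chi_\gamma$ satisfy
\[
\norm{w-z}_p\le\frac{\norm{w}_p}{2K},\qquad\max_\gamma|z_\gamma|\le\alpha .
\]
Then, with $\Theta:=\max\{1,|G|^{1/q-1/2}\}$,
\[
\dim\Y\ge\Big(\frac{\norm{w}_p}{2K\alpha\Theta}\Big)^2 .
\]
\end{lemma}

\begin{proof}
For each $y\in G$ there is $\phi_y\in\Y$ with $\norm{\phi_y}_q\le1$ and $\dual{\tau_yw,\phi_y}\ge\norm{w}_p/K$. It follows that $\dual{\tau_yz,\phi_y}\ge\norm{w}_p/(2K)$, and $\norm{\phi_y}_2\le\Theta$. Let $Q$ be the orthogonal projection of $L^2(G)$ onto~$\Y$. Then $\norm{Q\tau_yz}_2\ge\norm{w}_p/(2K\Theta)$ for every~$y$. On the other hand, $\tau_yz=\sum_\gamma z_\gamma\chi_\gamma(y)\chi_\gamma$, so
\[
\E_y\norm{Q\tau_yz}_2^2=\sum_\gamma z_\gamma^2\norm{Q\chi_\gamma}_2^2\le\alpha^2\dim\Y .\qedhere
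\]
\end{proof}

\subsubsection{Proof of statement (i)}

Let $1<p<2$. Let $\Gamma$ and $G$ both be the space of $t\times t$ matrices over~$\F_2$, with $\chi_X(M)=(-1)^{\sum_{a,b}X_{ab}M_{ab}}$. Write $\gb ji$ for the number of $i$-dimensional subspaces of~$\F_2^j$. We use three elementary facts (see, e.g.,~\cite[Chapter~1]{Sta}):
\begin{gather}
\prod_{l\ge1}(1-2^{-l})>\tfrac14,\qquad\gb ji\le4\cdot2^{i(j-i)},\label{eq:facts}\\
\sum_{l=0}^j\gb jl(-1)^l\,2^{l(l-1)/2}\xi^l=\prod_{l=0}^{j-1}(1-2^l\xi).\label{eq:qbin}
\end{gather}
Let $N_i(M)$ be the number of $i$-dimensional subspaces $V\subset\F_2^t$ with $MV=0$. For an integer $J\ge1$, define
\[
z:=\sum_{i=0}^t(-1)^i\,2^{i(i+1)/2}N_i,\qquad w:=\sum_{i=0}^{\min\{J,t\}}(-1)^i\,2^{i(i+1)/2}N_i .
\]

\begin{lemma}[A flat function close to a sparse one]
\label{lem:zw}
Put $\Lambda:=\{X:\rank X\le J\}$ and $\theta:=\frac1p-\frac12>0$. Then:
\begin{enumerate}[(a)]
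\item $w\in\U_\Lambda$, $|\Lambda|\le2^{2tJ}$, and $\norm{w}_p\ge\frac14$;
\item every Walsh coefficient of $z$ has modulus at most $2^{-t(t-1)/2}$;
\item $\norm{w-z}_p\le C\,2^{-\theta J^2/2}$, with $C$ independent of $t$ and~$J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\dim V=i$. The annihilator of $\{M:MV=0\}$ consists of the $2^{ti}$ matrices~$X$ whose row space $\operatorname{row}X$ lies in~$V$. Hence
\begin{equation}
\label{eq:ind}
\mathbf 1[MV=0]=2^{-ti}\sum_{X:\ \operatorname{row}X\subset V}\chi_X(M).
\end{equation}

(a) By~\eqref{eq:ind}, $w\in\U_\Lambda$. Each element of~$\Lambda$ is the product of a $t\times J$ and a $J\times t$ matrix, so $|\Lambda|\le2^{2tJ}$. On invertible matrices $w=1$, and by~\eqref{eq:facts} these have probability at least~$\frac14$. So $\norm{w}_p\ge\norm{w}_1\ge\frac14$.

(b) Let $\rank X=k$. Exactly $\gb{t-k}l$ subspaces of dimension $k+l$ contain $\operatorname{row}X$. By~\eqref{eq:ind} and~\eqref{eq:qbin} with $\xi=2^{k+1-t}$,
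\begin{align*}
z_X&=\sum_{l=0}^{t-k}\gb{t-k}l(-1)^{k+l}\,2^{(k+l)(k+l+1)/2-t(k+l)}\\
&=(-1)^k\,2^{k(k+1)/2-tk}\prod_{l=0}^{t-k-1}\big(1-2^{l+k+1-t}\big).
\end{align*}
If $k<t$, the factor with $l=t-k-1$ vanishes. If $k=t$, then $|z_X|=2^{-t(t-1)/2}$.

(c) The probability that $\dim\ker M=j$ is at most $\E N_j=\gb tj2^{-tj}\le4\cdot2^{-j^2}$. On this event $N_i=\gb ji$. Writing $j=i+l$ and using $p<2$, we get
\[
\norm{N_i}_p^p\le\sum_{l\ge0}4^p\,2^{pil}\cdot4\cdot2^{-(i+l)^2}\le64\cdot2^{-i^2}\sum_{l\ge0}2^{-l^2}\le128\cdot2^{-i^2}.
\]
Therefore
\[
\norm{w-z}_p\le128\sum_{i>J}2^{i(i+1)/2-i^2/p}=128\sum_{i>J}2^{i/2-\theta i^2}\le C\,2^{-\theta J^2/2}.\qedhere
\]
\end{proof}

\begin{proposition}[Finite model: Nonlinear case]
\label{prop:finnonlin}
Let $1<p<2$ and $K\ge1$. There is an integer $J$ with $1\le J\le C_1\sqrt{\log(2K)}$, where $C_1$ depends only on~$p$, such that the following holds for every $t\ge1$. The set $\Lambda$ of $t\times t$ matrices of rank at most~$J$ has at most $2^{2tJ}$ elements, and every $K$-norming space for~$\U_\Lambda$ has dimension at least $2^{t(t-1)}/(64K^2)$.
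\end{proposition}

\begin{proof}
By Lemma~\ref{lem:zw}(a) and~(c), we can choose such a $J$ with $\norm{w-z}_p\le1/(8K)\le\norm{w}_p/(2K)$. Apply Lemma~\ref{lem:flat} with $\alpha=2^{-t(t-1)/2}$. Here $\Theta=1$, because $q>2$.
\end{proof}

Put $\lambda:=\log(2K)$ and $t:=\lfloor(\log_2n)/(2J)\rfloor$, so that $|\Lambda|\le n$. Suppose that $\lambda\le c\log n$ with $c$ small. Then $t\ge2$ and $t\ge\log n/(4C_1\sqrt\lambda)$. Since $64K^2\le e^{6\lambda}$ and $\lambda\le c^2(\log n)^2/\lambda$, every $K$-norming space~$\Y$ satisfies
\[
\log\dim\Y\ge\frac{\log2}2\,t^2-6\lambda\ge\Big(\frac{\log2}{32C_1^2}-6c^2\Big)\frac{(\log n)^2}\lambda .
\]
For small~$c$ the factor in parentheses exceeds~$c$. This proves~(i).\qed

\subsubsection{Proof of statement (ii)}

Let $p>2$, and let $A_p$ be the constant in Khintchine's inequality. Put $N_*:=(2KA_p)^{-p}n^{p/2}$. We find a space for which $\dim\Y\ge N_*/(8K^2)$. If $N_*<1$, any nonzero trial space will do. Otherwise choose $\Gamma$ so that $N:=|\Gamma|$ satisfies $N_*/2\le N\le N_*$.

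Let $\gamma_1,\dots,\gamma_n$ be independent and uniform in~$\Gamma$. Put $w:=n^{-1}\sum_i\chi_{\gamma_i}$ and $z:=\mathbf 1_{\{0\}}$. Then $w(0)=1$, so $\norm{w}_p\ge N^{-1/p}$. For $x\ne0$, the value $w(x)$ is a mean of $n$ independent random signs. Hence the expectation of $\norm{w-z}_p^p$ is at most $A_p^pn^{-p/2}$, and for some choice of the~$\gamma_i$,
\[
\norm{w-z}_p\le A_pn^{-1/2}\le\frac{N^{-1/p}}{2K}\le\frac{\norm{w}_p}{2K}.
\]
Apply Lemma~\ref{lem:flat} with $\Lambda=\{\gamma_1,\dots,\gamma_n\}$, $\alpha=1/N$ and $\Theta=N^{1/2-1/p}$. It gives $\dim\Y\ge N/(4K^2)\ge N_*/(8K^2)$.\qed

\subsubsection{Proof of statement (iii)}

By H\"older's inequality, the products in~\eqref{eq:even} belong to~$L^q(\Omega)$. Their span $\Y=B^*\V_m$ is generated by the monomials of degree $p-1$ in a basis of~$\U_n$, which gives the bound on~$m$. Since $p$ is even, for each $w\in\U_n$ the function $\phi:=w^{p-1}\in\Y$ satisfies $\dual{w,\phi}=\norm{w}_p\norm{\phi}_q$. Thus $\Y$ is $1$-norming for~$\U_n$, and Lemma~\ref{lem:red}(ii) applies.\qed

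\end{document}
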